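\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{fact}[thm]{Fact}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\DeclareMathOperator*{\E}{\mathbf{E}}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\corr}{cor}
\DeclareMathOperator{\len}{len}
\DeclareMathOperator{\Tr}{Tr}
\newcommand{\SUM}{\mathrm{SUM}}
\newcommand{\AC}{\mathsf{AC}^0}
\newcommand{\F}{\mathbb{F}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\zo}{\{0,1\}}

\begin{document}

\title{The Approximate Degree of DNF Formulas on Random Inputs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Sherstov proved that polynomial-size DNF formulas can require degree
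$n^{1-\delta}$ for pointwise approximation. Under the uniform
distribution, polylogarithmic degree suffices by the
Linial--Mansour--Nisan theorem. We show that this saving is lost if the
approximating polynomial must stay bounded. For all constants $\delta>0$
and $C\geq1$, we give an explicit, nearly balanced, polynomial-size DNF
formula whose covariance under the \emph{uniform} distribution with every
polynomial $p\colon\zo^n\to[-1,1]$ of degree at most $n^{1-\delta}$ is
$o(n^{-C})$. We also obtain the following.
\begin{enumerate}
\item The $k$-SUM function over groups of polynomial size has approximate
degree $n^{1-O(k^{-1/9})}$. This gives a short proof of Sherstov's
theorem, with a natural hard function.
\item For DNF formulas of polylogarithmic width, bounded approximation
on random inputs can require degree $(\frac12-o(1))n$.
\item On uniformly random inputs, polynomial-size DNF formulas can require
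$n^{1-\delta}$ communication, both in the quantum model and in the
number-on-the-forehead model with any fixed number of players.
\end{enumerate}
The proof amplifies hardness by manipulating the generating functions of
planted distributions.
\end{abstract}

\maketitle

\section{Introduction}

The $\epsilon$-approximate degree $\deg_\epsilon(f)$ of a Boolean function
$f$ is the least degree of a real polynomial that is within $\epsilon$ of
$f$ at every input. Lower bounds on it yield lower bounds for quantum
algorithms and communication protocols, and much effort has gone into
proving them for $\AC$, the class of polynomial-size constant-depth
circuits. Nisan and Szegedy~\cite{NS} obtained the exponent $1/2$, and
Aaronson and Shi~\cite{AS} the exponent $2/3$. Bun and Thaler~\cite{BT}
reached $1-\delta$ for every $\delta>0$, at a depth depending on $\delta$.
Sherstov~\cite{She22} then reached $1-\delta$ with DNF formulas. His
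theorem has recently been applied to quantum proofs~\cite{BJK} and to
shallow quantum circuits~\cite{SW}.

These are worst-case results, and on random inputs $\AC$ looks entirely
different. Linial, Mansour, and Nisan~\cite{LMN} showed that every $\AC$
function is close, in mean square under the uniform distribution, to a
polynomial of polylogarithmic degree. This suggests that the near-linear
lower bounds depend on specially designed inputs.

However, the polynomials of~\cite{LMN} can be very large on a few inputs,
whereas those that arise from algorithms and protocols describe
probabilities and are therefore bounded. The relevant question for these
applications is how well a \emph{bounded} polynomial of low degree can
predict an $\AC$ function on a random input. We show that even for DNF
formulas, degree $n^{1-\delta}$ may be essentially no better than
degree~$0$.

\subsection{DNF formulas under the uniform distribution}

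Call a function \emph{bounded} if all its values lie in $[-1,1]$. Define
\[
 \corr_d(f)=\max\{|\Cov(f,p)| : p\text{ is bounded and }\deg p\leq d\},
\]
where $\Cov(f,p)=\E[fp]-\E f\E p$ under the uniform distribution.

\begin{thm}[Main result]\label{thm:main}
Fix $\delta>0$ and $C\geq1$. There are explicit functions
$f\colon\zo^n\to\zo$, computable by DNF formulas of size $n^{O(1)}$ and
width $O(\log n)$, such that
\[
 \E f=\tfrac12+o(1),\qquad \corr_{n^{1-\delta}}(f)=o(n^{-C}).
\]
\end{thm}

The same holds for CNF formulas, by negation. If $\deg_\epsilon(f)\leq d$
with $\epsilon<1/2$, then $\corr_d(f)\geq(1-2\epsilon)\Var f$. Hence
Theorem~\ref{thm:main} strengthens the worst-case bound
$\deg_{1/2-n^{-C}}(f)\geq n^{1-\delta}$ for polynomial-size DNF formulas.

The covariance cannot be made $n^{-\omega(1)}$. Indeed, a nearly balanced
DNF formula with $s$ terms has a term of probability $\Omega(1/s)$, and
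this term has degree $O(\log s)$ and covariance $\Omega(1/s)$ with the
formula. Logarithmic width is also necessary: under the uniform
distribution, a formula of width $w$ is approximated to any constant error
by a decision tree of depth $2^{O(w)}$~\cite{Tre}. In particular, the
constant-width formulas of~\cite{She22} are easy on uniform inputs.

Two distributions are \emph{$d$-wise indistinguishable} if they have the
same marginals on every set of at most $d$ coordinates~\cite{BIVW}.
Bazzi~\cite{Baz} showed that $O(\log^2n)$-wise \emph{independence} fools
polynomial-size DNF formulas. We obtain the following contrast.

\begin{cor}\label{cor:indist}
For $f$ as in Theorem~\ref{thm:main}, the uniform distributions on
$f^{-1}(0)$ and $f^{-1}(1)$ are within statistical distance $o(n^{-C})$
of a pair of $n^{1-\delta}$-wise indistinguishable distributions.
\end{cor}

\subsection{The $k$-SUM problem}

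Let $G$ be a finite abelian group. Define $\SUM_{n,k}\colon G^n\to\zo$ by
$\SUM_{n,k}(x)=1$ if and only if $\sum_{i\in S}x_i=0$ for some $k$-element
set $S\subseteq[n]$. Here the degree of a function on $G^n$ counts group
elements rather than bits, which only strengthens a lower bound
(Section~\ref{sec:notation}).

Belovs and \v{S}palek~\cite{BS} showed that the quantum query complexity
of $k$-SUM over large groups is $\Theta(n^{k/(k+1)})$. Their adversary
argument does not bound approximate degree, and determining the latter
was raised as an open problem in~\cite{BKT}. The best published lower
bound that we know of is $\tilde\Omega(n^{2/3})$, inherited from $k=2$.

For $\tau\in G$, the \emph{planted distribution} $\pi_{n,k,\tau}$ is
sampled by choosing a uniformly random $k$-element set $S$, and then a
uniformly random $x\in G^n$ subject to $\sum_{i\in S}x_i=\tau$. All our
results derive from the next theorem.

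\begin{thm}\label{thm:planted}
Let $\delta\in(0,1/2]$ and $C\geq1$. There is an integer
$k_0(\delta,C)=O(C/\delta^9)$ such that the following holds for each fixed
$k\geq k_0$ and all $n\geq n_0(\delta,C,k)$. For every finite abelian
group $G$, every $\tau\in G$, and every bounded $p\colon G^n\to\R$ of
degree at most $n^{1-\delta}$,
\[
 \Bigl|\E_{\pi_{n,k,\tau}}p-\E p\Bigr|\leq n^{-C}.
\]
\end{thm}

\begin{cor}\label{cor:ksum}
Fix $k\geq k_0(\delta,C+1)$. If $n$ is large and $|G|\geq2n^{k+C}$, then
\[
 \deg_{1/2-n^{-C}}(\SUM_{n,k})>n^{1-\delta}.
\]
In particular, $\deg_{1/3}(\SUM_{n,k})\geq n^{1-O(k^{-1/9})}$ for fixed
$k$ and $|G|\geq2n^{k+1}$.
\end{cor}

A change of encoding recovers the constant-width Theorems~1.1 and~1.2
of~\cite{She22}; see Section~\ref{sec:ksum}.

\subsection{Linear degree}

Our estimates remain useful when $k$ grows with $n$. This gives a bound
within a factor $2+o(1)$ of the trivial upper bound $n$.

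\begin{thm}\label{thm:linear}
There are functions $f\colon\zo^n\to\zo$, computable by DNF formulas of
width $\log^{O(1)}n$, such that $\E f=\frac12+o(1)$ and $\corr_d(f)=o(1)$
for some $d=(\frac12-o(1))n$.
\end{thm}

These formulas have quasipolynomial size, and their construction uses a
random matrix. We do not settle whether polynomial-size $\AC$ circuits can
have linear approximate degree. As in~\cite{She22}, the exponent in the
size bound of Theorem~\ref{thm:main} depends on $\delta$ and $C$.

\subsection{Multiparty and quantum communication}

In the $\kappa$-party number-on-the-forehead model, a function has
$\kappa$ arguments and player $i$ sees all but the $i$-th.
Sherstov~\cite{She22} proved near-linear worst-case lower bounds for DNF
formulas in this model and in the two-party quantum model. Hardness need
not survive when the inputs are independent. Two-party set disjointness,
for example, has linear worst-case complexity but complexity
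$\tilde O(\sqrt n)$ under every product distribution~\cite{BFS}. We prove
near-linear bounds when all input bits are independent and unbiased.

\begin{thm}\label{thm:comm}
Fix $\kappa\geq2$ and $\delta>0$. There are functions
$F\colon(\zo^n)^\kappa\to\zo$ of each of the following kinds.
\begin{enumerate}
\item $F$ is an explicit polynomial-size DNF formula, and every randomized
number-on-the-forehead protocol of cost at most $n^{1-\delta}$ computes
$F$ on a uniformly random input with probability at most $\frac12+o(1)$.
\item $F$ is a DNF formula of width $\log^{O(1)}n$, and the same holds for
protocols of cost at most $c_\kappa n$, for a constant $c_\kappa>0$.
\end{enumerate}
For $\kappa=2$, both statements also hold for quantum protocols with
arbitrary prior entanglement.
\end{thm}

The number of players is fixed here, whereas the worst-case bounds
of~\cite{She22} allow it to grow logarithmically.

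\subsection{Previous approaches}

Bun and Thaler~\cite{BT} introduced the strategy of improving the exponent
in rounds, each of which shrinks its distance from $1$ by a constant
factor. A round composes the current function with a gadget, restricts it
to sparse inputs, and compresses those inputs. Sherstov~\cite{She22}
designed a round that preserves constant width, using balanced colorings
and indistinguishable distributions on sparse strings. In both papers the
function and its hard distribution are rebuilt in every round, and the
analysis gives no information about uniform inputs.

For bounded polynomials on uniform inputs, the best earlier exponent that
we know of for $\AC$ is $2/3$, implicit in Zhandry's polynomial-method
analysis of collisions in random functions~\cite{Zha}. Belovs
et~al.~\cite{BBH} proved average-case quantum query lower bounds for
$k$-SUM with the adversary method, which does not apply to polynomials.

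\subsection{Our proof}

We keep the round-by-round strategy of~\cite{BT}, but the problem is
always planted $k$-SUM. Only $k$ changes.

We represent the operation of planting values at random positions by its
probability generating function $P$. Our goal is to replace $P-1$ by a
polynomial $Y$ with small coefficients, modulo an ideal $\I_t$ that is
invisible to tests of degree less than $t$. The degree of $Y$ is the number
of input positions used, so we want it to be not much larger than $t$. Two
operations alternate.

The first reduces the error. Splitting the target $\tau$ into random
summands and multiplying the corresponding replacements raises their norm
to a power. The important point is that the result is a replacement for
another planted $k$-SUM distribution, because any proper subset of the
summands is uniformly distributed.

The second raises $t$. If $P-1\equiv Y$ modulo $\I_t$, then $(P-1-Y)^D$
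lies in $\I_{Dt}$. It follows that $(P-1)^{2D}$ has an exponentially small
replacement modulo $\I_{Dt}$. Since all powers of $P$ have norm $1$,
Markov's inequality for polynomials turns this into a small replacement
for $P-1$ itself.

Several ingredients are standard. Planting at random positions is a form
of symmetrization~\cite{Amb}, and the first operation is additive secret
sharing. Our use of Markov's inequality is the dual form of the
Nisan--Szegedy bound for OR~\cite{NS,Spa}, written as a statement about
zeros at $1$ in the style of~\cite{BEK}. The passage to communication is
the generalized discrepancy method for composed
functions~\cite{She11,SZ,BNS}.

\section{Preliminaries}

\subsection{General notation}\label{sec:notation}

We write $\log$ for the logarithm to base $2$, and $[n]=\{1,\dots,n\}$.
Expectations are uniform unless a distribution is indicated. For a formal
polynomial $Y$, let $\|Y\|$ be the sum of the absolute values of its
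coefficients. This norm is submultiplicative.

For a finite alphabet $\Sigma$, the \emph{degree} of
$p\colon\Sigma^n\to\R$ is the least $d$ such that $p$ is a sum of
functions of at most $d$ coordinates each. For $\Sigma=\zo$ this is the
usual degree. The definitions of $\deg_\epsilon$ and $\corr_d$ extend
accordingly.

Fixing coordinates does not increase degree, and adding dummy coordinates
does not change $\corr_d$. If each symbol is encoded by a block of bits,
then a polynomial of degree $d$ in the bits has degree at most $d$ in the
symbols. In particular, for $\Sigma=\zo^a$, an upper bound on $\corr_d$
over $\Sigma$ implies the same bound over bits. We also use the bound
$|\Cov(h,p)|\leq2\E|h|$, valid for all bounded~$p$.

\subsection{A univariate identity}

\begin{lem}\label{lem:markov}
Let $J\geq1$ and $L\geq2J^2$ be integers. There are real polynomials $A$
and $B$, of degrees at most $L$ and $L-J$ respectively, such that
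\[
 z-1=A(z)+(z-1)^JB(z),\qquad \|A\|\leq\frac{4J^2}{L},\qquad
 \|B\|\leq4L^J.
\]
\end{lem}

\begin{proof}
Let $q$ be a polynomial of degree less than $J$ with $|q|\leq1$ on
$\{0,1,\dots,L\}$. Put $M=\max_{[0,L]}|q'|$, so that $|q|\leq1+M/2$ on
$[0,L]$. Markov's inequality for polynomials gives
\[
 M\leq\frac{2J^2}{L}\Bigl(1+\frac M2\Bigr)\leq\frac{2J^2}{L}+\frac M2.
\]
Hence $|q(1)-q(0)|\leq M\leq4J^2/L$. By the Hahn--Banach theorem, there
are reals $\omega_0,\dots,\omega_L$ with $\sum_a|\omega_a|\leq4J^2/L$ and
\[
 \sum_{a=0}^L\omega_aq(a)=q(1)-q(0)\qquad\text{whenever }\deg q<J.
\]
Set $A(z)=\sum_a\omega_az^a$. Taking $q(a)=a(a-1)\cdots(a-j+1)$ for
$0\leq j<J$ shows that $A(z)$ and $z-1$ have the same derivatives of order
less than $J$ at $z=1$. Thus $B(z)=(z-1-A(z))/(z-1)^J$ is a polynomial of
degree at most $L-J$.

The numerator has norm at most $4$. Each of the $J$ divisions by $z-1$
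multiplies the norm by at most $L$, because the quotient has at most $L$
coefficients and each is a partial sum of the coefficients of the dividend.
\end{proof}

\subsection{Communication}

A \emph{cylinder intersection} on $X_1\times\cdots\times X_\kappa$ is a
product of $\kappa$ functions with values in $\zo$, the $i$-th of which
ignores the $i$-th argument. A real function has \emph{weight at most $w$}
if it is a linear combination of cylinder intersections whose coefficients
have absolute values summing to at most $w$.

\begin{fact}\label{fact:weight}
The acceptance probability of a randomized number-on-the-forehead protocol
of cost $c$ has weight $2^{O(c+1)}$~\cite{BNS}. The same holds for
two-party quantum protocols with prior entanglement, by~\cite{LS} and
Grothendieck's inequality.
\end{fact}

\begin{fact}[Babai, Nisan, and Szegedy~\cite{BNS}]\label{fact:bns}
For every $\phi\colon X_1\times\cdots\times X_\kappa\to\{-1,1\}$ and every
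cylinder intersection $\chi$,
\[
 \bigl|\E[\phi\chi]\bigr|^{2^{\kappa-1}}\leq
 \E_{x_2^0,x_2^1,\dots,x_\kappa^0,x_\kappa^1}\,
 \Bigl|\E_{x_1}\prod_{b_2,\dots,b_\kappa\in\zo}
 \phi(x_1,x_2^{b_2},\dots,x_\kappa^{b_\kappa})\Bigr|.
\]
\end{fact}

\section{An algebra of planted distributions}

\subsection{Generating functions}

Fix a finite abelian group $G$, and consider the polynomial ring
$\mathcal R=\R[z_\sigma:\sigma\in G]$. To distinguish the total degree of
$Y\in\mathcal R$ from the degree of a test $p$, we call it the
\emph{length} of $Y$ and write $\len Y$, with $\len0=0$. Put
\[
 u=\E_{\sigma\in G}z_\sigma,\qquad
 P_{k,\tau}=\E_{\sigma_1+\cdots+\sigma_k=\tau}
 z_{\sigma_1}\cdots z_{\sigma_k}.
\]
Thus $\len P_{k,\tau}=k$ and $\|P_{k,\tau}\|=1$.

For real $t\geq1$, let $\I_t$ be the ideal generated by $u-1$ and by all
products $(z_{\sigma_1}-1)\cdots(z_{\sigma_j}-1)$ with $j\geq t$, where
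the $\sigma_i$ need not be distinct. Multiplying generators shows that
\begin{equation}\label{eq:power}
 \I_t^{\,D}\subseteq\I_{Dt}\qquad(D=1,2,\dots).
\end{equation}

Given $p\colon G^n\to\R$, define a linear functional $\Lambda_p$ on the
polynomials of length at most $n$ by
\[
 \Lambda_p(z_{\sigma_1}\cdots z_{\sigma_j})=
 \E_{a_1,\dots,a_j}\ \E_x\,[\,p(x)\mid
 x_{a_1}=\sigma_1,\dots,x_{a_j}=\sigma_j\,],
\]
where $(a_1,\dots,a_j)$ is a uniformly random sequence of distinct elements
of $[n]$. The right-hand side does not depend on the order of the
$\sigma_i$, so $\Lambda_p$ is well defined. For $k\leq n$,
\begin{equation}\label{eq:advantage}
 \Lambda_p(P_{k,\tau}-1)=\E_{\pi_{n,k,\tau}}p-\E p.
\end{equation}
If $p$ is bounded, then $|\Lambda_p(Y)|\leq\|Y\|$.

\begin{lem}\label{lem:ideal}
If $\deg p<t$, then $\Lambda_p(Y)=0$ for every $Y\in\I_t$ of length at
most $n$.
\end{lem}

\begin{proof}
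In the variables $w_\sigma=z_\sigma-1$, all generators of $\I_t$ are
homogeneous, including $u-1=\E_\sigma w_\sigma$. Write $Y$ in terms of the
generators and discard the homogeneous components of degree above $n$.
This shows that $Y$ is a linear combination of polynomials of two kinds:
\begin{enumerate}
\item $(u-1)z_{\sigma_1}\cdots z_{\sigma_j}$ with $j\leq n-1$;
\item $(z_{\sigma_1}-1)\cdots(z_{\sigma_j}-1)$ with $t\leq j\leq n$.
\end{enumerate}
The functional vanishes on the first kind, since planting a uniformly
random value at an unused position does not change the distribution of
$x$. On the second kind its value is
\[
 \E_{a_1,\dots,a_j}\sum_{R\subseteq[j]}(-1)^{j-|R|}
 \E_x\,[\,p(x)\mid x_{a_i}=\sigma_i\text{ for all }i\in R\,].
\]
By linearity in $p$, we may assume that $p$ depends on fewer than $t$
coordinates. For each sequence $(a_1,\dots,a_j)$, some $a_i$ is then
irrelevant to $p$. The terms for $R$ and $R\cup\{i\}$, where $i\notin R$,
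cancel in pairs.
\end{proof}

\subsection{Hidden sums}

\begin{defn}
A positive integer $k$ is \emph{$(s,t,\epsilon)$-hidden} if for every
$\tau\in G$ there is $Y_\tau\in\mathcal R$ with
\[
 \len Y_\tau\leq s,\qquad P_{k,\tau}-1\equiv Y_\tau\pmod{\I_t},\qquad
 \|Y_\tau\|\leq\epsilon.
\]
\end{defn}

The property is preserved when $s$ or $\epsilon$ increases or $t$
decreases.

\begin{prop}\label{prop:hidden}
Suppose that $k'$ is $(s,t,\epsilon)$-hidden, $k\geq k'$, and $n\geq k+s$.
Then every bounded $p\colon G^n\to\R$ of degree less than $t$ satisfies
$|\E_{\pi_{n,k,\tau}}p-\E p|\leq\epsilon$ for all $\tau\in G$.
\end{prop}

\begin{proof}
If $k=k'$, then by \eqref{eq:advantage} and Lemma~\ref{lem:ideal} the
difference equals $\Lambda_p(Y_\tau)$, which is at most $\epsilon$ in
absolute value.

If $k>k'$, first assign uniformly random values to $k-k'$ random positions,
and let $\tau'$ be their sum. Filling the other $n'=n-k+k'\geq k'+s$
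positions uniformly gives the uniform distribution. Filling them according
to $\pi_{n',k',\tau-\tau'}$ gives $\pi_{n,k,\tau}$. Now apply the first
case to each restriction of $p$.
\end{proof}

\section{Hardness amplification}

\subsection{Reducing the error}

\begin{lem}\label{lem:product}
If $k$ is $(s,t,\epsilon)$-hidden, then $Kk$ is
$(Ks,t,\epsilon^K)$-hidden for every integer $K\geq1$.
\end{lem}

\begin{proof}
Let $(\tau_1,\dots,\tau_K)$ be uniformly random subject to
$\sum_i\tau_i=\tau$. Then $\E\prod_{i=1}^KP_{k,\tau_i}=P_{Kk,\tau}$. For a
proper subset $R\subsetneq[K]$, the $\tau_i$ with $i\in R$ are independent
and uniform, so
\[
 \E\prod_{i\in R}P_{k,\tau_i}=u^{k|R|}\equiv1\pmod{\I_t}.
\]
Therefore, modulo $\I_t$,
\[
 \E\prod_{i=1}^KY_{\tau_i}\equiv\E\prod_{i=1}^K(P_{k,\tau_i}-1)
 \equiv P_{Kk,\tau}+\sum_{R\subsetneq[K]}(-1)^{K-|R|}=P_{Kk,\tau}-1.
\]
The left-hand side has length at most $Ks$ and norm at most $\epsilon^K$.
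\end{proof}

\subsection{Raising the degree}

\begin{lem}\label{lem:boost}
Let $D\geq1$ and $L\geq8D^2$ be integers. If $k$ is
$(s,t,\epsilon)$-hidden with $\epsilon\leq1/(12L^3)$, then $k$ is also
\[
 \Bigl(2Ds+kL,\ Dt,\ \frac{20D^2}{L}\Bigr)\text{-hidden}.
\]
\end{lem}

\begin{proof}
Fix $\tau$, and write $P=P_{k,\tau}$, $X=P-1$, and $Y=Y_\tau$. Since
$X-Y\in\I_t$, equation~\eqref{eq:power} gives $(X-Y)^i\in\I_{Dt}$ for all
$i\geq D$. Expanding $X^{2D}=(Y+(X-Y))^{2D}$ therefore yields
\[
 X^{2D}\equiv W\pmod{\I_{Dt}},\qquad\text{where}\quad
 W=\sum_{i=0}^{D-1}\binom{2D}{i}Y^{2D-i}(X-Y)^i.
\]
We have $\|Y\|\leq\epsilon\leq1$ and $\|X-Y\|\leq3$. Hence
\[
 \|W\|\leq4^D\epsilon^D3^D=(12\epsilon)^D,\qquad \len W\leq2D(s+k).
\]
Apply Lemma~\ref{lem:markov} with $J=2D$ and substitute $z=P$:
\[
 X=A(P)+X^{2D}B(P)\equiv A(P)+W\,B(P)\pmod{\I_{Dt}}.
\]
The last polynomial has length at most
\[
 \max\{kL,\ 2D(s+k)+k(L-2D)\}=2Ds+kL.
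\]
Because $\|P\|=1$, its norm is at most
\[
 \|A\|+\|W\|\,\|B\|\leq\frac{16D^2}{L}+4(12\epsilon L^2)^D
 \leq\frac{16D^2}{L}+\frac4L\leq\frac{20D^2}{L}.\qedhere
\]
\end{proof}

\subsection{Specializing the parameters}

Put $\delta_r=2(2/3)^r$.

\begin{thm}\label{thm:iterate}
For every integer $r\geq0$ and every real $T\geq1$, the integer $32^r$ is
\[
 \bigl(320\cdot160^r\,T^{1+\delta_r},\ T,\ \tfrac12T^{-1/3}\bigr)
 \text{-hidden}.
\]
\end{thm}

\begin{proof}
We use induction on $r$. Since $P_{1,\tau}-1=z_\tau-1\in\I_1$, the integer
$1$ is $(0,1,0)$-hidden. Apply Lemma~\ref{lem:boost} with
$D=\lceil T\rceil$ and $L=40D^3\leq320T^3$. It shows that $1$ is
$(L,D,1/(2D))$-hidden, which proves the case $r=0$.

Now let $r\geq1$. Apply the induction hypothesis at $T^{2/3}$, and then
Lemma~\ref{lem:product} with $K=32$. This shows that $32^r$ is
$(s,T^{2/3},\epsilon)$-hidden, where
\[
 s=32\cdot320\cdot160^{r-1}\,T^{2/3+\delta_r},\qquad
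 \epsilon=2^{-32}\,T^{-64/9}.
\]
Set $D=\lceil T^{1/3}\rceil\leq2T^{1/3}$ and $L=40D^3\leq320T$. Since
$12L^3<2^{29}T^3\leq1/\epsilon$, Lemma~\ref{lem:boost} applies. The
resulting parameters satisfy
\begin{gather*}
 2Ds+32^rL\leq320\cdot160^{r-1}(128+32)\,T^{1+\delta_r}
 =320\cdot160^r\,T^{1+\delta_r},\\
 DT^{2/3}\geq T,\qquad
 \frac{20D^2}{L}=\frac1{2D}\leq\frac12T^{-1/3}.\qedhere
\end{gather*}
\end{proof}

One more application of Lemma~\ref{lem:product}, followed by
Proposition~\ref{prop:hidden}, gives the estimate that we will use. None of
its parameters depends on $G$.

\begin{cor}\label{cor:general}
Let $r\geq0$ and $K\geq1$ be integers, and let $T\geq1$. Suppose that
\[
 k\geq K\cdot32^r,\qquad n\geq k+320K\cdot160^r\,T^{1+\delta_r}.
\]
Then every bounded $p\colon G^n\to\R$ of degree less than $T$ satisfies
$|\E_{\pi_{n,k,\tau}}p-\E p|\leq T^{-K/3}$ for all $\tau\in G$.
\end{cor}

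\section{Main results}

\subsection{The $k$-SUM problem}\label{sec:ksum}

\begin{proof}[Proof of Theorem~\ref{thm:planted}]
Let $r$ be the least integer with $\delta_r\leq\delta$, let
$K=\lceil6C\rceil$, and put $k_0=K\cdot32^r$. Since $\log_{3/2}32<9$, we
have $k_0=O(C/\delta^9)$. Take $T=2n^{1-\delta}$. Then
$T^{1+\delta_r}=O(n^{1-\delta^2})=o(n)$, so Corollary~\ref{cor:general}
applies for large $n$. Since $T\geq\sqrt n$, its bound is at most $n^{-C}$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:ksum}]
Put $\gamma=n^{-C}$. Suppose that a function of degree at most
$n^{1-\delta}$ approximates $\SUM_{n,k}$ within $\frac12-\gamma$.
Subtracting $\frac12$ gives a bounded function $p$ that is at least
$\gamma$ on inputs with a solution and at most $-\gamma$ elsewhere. A
uniform input has a solution with probability at most
$n^k/|G|\leq\gamma/2$, so $\E p\leq0$. On the other hand,
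$\E_{\pi_{n,k,0}}p\geq\gamma$. This contradicts Theorem~\ref{thm:planted}
with $C+1$ in place of $C$. For the last assertion, take $C=1$ and
$\delta=\Theta(k^{-1/9})$.
\end{proof}

To recover the constant-width formulas of~\cite{She22}, take
$G=\mathbb Z_b^{\,a}$ with $b=\lceil n^\delta\rceil$ and
$a=\lceil(k+C+1)/\delta\rceil$. Introduce one Boolean variable for each
statement ``digit $j$ of $x_i$ equals $v$.'' There are
$N=nab=O(n^{1+\delta})$ variables. On valid encodings, $\SUM_{n,k}$ agrees
with a monotone DNF formula of constant width $ka$, which has one term for
each possible solution. By Corollary~\ref{cor:ksum}, approximating this
formula within $\frac12-N^{-C/2}$ requires degree $\Omega(N^{1-2\delta})$.

\subsection{From planted inputs to uniform inputs}

From now on $G=\F_q$, where $q$ is a power of $2$. For $x\in\F_q^m$ and a
$k$-element set $S\subseteq[m]$, let $E_S(x)$ be the indicator of
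$\sum_{i\in S}x_i=0$. Write
\[
 g=\SUM_{m,k},\qquad Z=\sum_SE_S,\qquad \lambda=\E Z=\frac1q\binom mk.
\]
Any two distinct sets have linearly independent characteristic vectors, so
the $E_S$ are pairwise independent. Consequently,
\begin{equation}\label{eq:second}
 \E|Z-g|\leq\E\binom Z2\leq\frac{\lambda^2}{2}.
\end{equation}

Our hard functions are disjunctions of independent copies of $g$.

\begin{lem}\label{lem:or}
Suppose that $\lambda\leq1/2$, and put $M=\lfloor(\ln2)/\lambda\rfloor$.
Let $f\colon\F_q^{Mm}\to\zo$ be the OR of copies $g_1,\dots,g_M$ of $g$ on
disjoint blocks. Then $\E f=\frac12+O(\lambda)$, and
$\corr_d(f)\leq M\corr_d(g)$ for every $d$.
\end{lem}

\begin{proof}
By \eqref{eq:second}, $\gamma=\E g$ satisfies
$\gamma=\lambda+O(\lambda^2)$. Therefore
$1-\E f=(1-\gamma)^M=\frac12+O(\lambda)$. Next, telescoping gives
\[
 f-\E f=\sum_{b=1}^M(1-\gamma)^{M-b}(g_b-\gamma)\prod_{a<b}(1-g_a).
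\]
Multiply by a bounded $p$ of degree at most $d$. Conditioning on all blocks
other than the $b$-th shows that the $b$-th term has expectation at most
$\corr_d(g)$ in absolute value.
\end{proof}

Replacing $g$ by $Z$ in this lemma would give covariance $o(1)$. To obtain
an arbitrarily small inverse polynomial, we expand $g$ to higher order.

\begin{lem}\label{lem:block}
Fix $\delta\in(0,1/2]$ and $C\geq1$, and put
$k=2\max\{k_0(\delta/2,C),\lceil C\rceil\}$. If $\lambda\leq m^{-\delta}$,
then $\corr_{m^{1-\delta}}(g)=O(m^{-C})$, with an implied constant that
depends only on $\delta$ and $C$.
\end{lem}

\begin{proof}
We may assume that $m$ is large. Let $p$ be bounded and of degree at most
$m^{1-\delta}$, and put $j=\lceil C/\delta\rceil$. The Bonferroni
inequalities give
\begin{equation}\label{eq:bonf}
 \Bigl|g-\sum_{i=1}^{j-1}(-1)^{i-1}\binom Zi\Bigr|\leq\binom Zj.
\end{equation}

Fix $1\leq i\leq j$. The function $i!\binom Zi$ is the sum of
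$E_{S_1}\cdots E_{S_i}$ over all sequences of distinct $k$-element sets.
Call such a sequence \emph{loose} if
\[
 |S_1\cup\cdots\cup S_i|>ik-k/2.
\]
In a loose sequence, fewer than $k/2$ elements are covered more than once.
Hence every set has more than $k/2$ \emph{private} elements, which lie in
no other set of the sequence. In particular, the characteristic vectors are
linearly independent and $\E[E_{S_1}\cdots E_{S_i}]=q^{-i}$.

Write $i!\binom Zi=Z_i'+Z_i''$, where $Z_i'$ collects the loose sequences.
Then $\E Z_i'\leq\lambda^i$. We will show that
\begin{equation}\label{eq:two}
 |\Cov(Z_i',p)|=O(m^{-C}),\qquad \E Z_i''=O(m^{-k/2}).
\end{equation}
Since $k/2\geq C$ and $\lambda^j\leq m^{-C}$, the lemma then follows from
\eqref{eq:bonf}.

\smallskip
\emph{Loose sequences.} The \emph{type} of a sequence is
$(a_1,\dots,a_i)$, where
$a_l=|S_l\setminus(S_1\cup\cdots\cup S_{l-1})|$. Looseness depends only on
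the type, and in a loose type every $a_l$ exceeds $k/2$.

Fix a loose type. A uniformly random sequence of this type can be drawn one
set at a time, because the number of choices at each step depends only on
the type. Let $\mu_l$ be the distribution of $x$ obtained by drawing
$S_1,\dots,S_l$ in this way and then drawing $x$ uniformly subject to
$E_{S_1}=\cdots=E_{S_l}=1$. Thus $\mu_0$ is uniform.

To compare $\mu_l$ with $\mu_{l-1}$, draw $S_l$ in both experiments. Put
$R=S_1\cup\cdots\cup S_{l-1}$, and condition on $S_1,\dots,S_{l-1}$, on
$S_l\cap R$, and on $x|_R$. These data have the same joint distribution in
the two experiments, since the equation for $S_l$ involves a coordinate
outside $R$. Under $\mu_{l-1}$, the remaining $m'=m-|R|$ coordinates are
uniform. Under $\mu_l$, they have the distribution $\pi_{m',a_l,\tau}$ with
$\tau=-\sum_{v\in S_l\cap R}x_v$.

Now $m'\geq m-jk$, so $\deg p\leq(m')^{1-\delta/2}$. Also
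$k_0(\delta/2,C)\leq a_l\leq k$. Theorem~\ref{thm:planted} therefore gives
$|\E_{\mu_l}p-\E_{\mu_{l-1}}p|=O(m^{-C})$. Summing over $l$ yields
$|\E_{\mu_i}p-\E p|=O(m^{-C})$.

If $H$ is the part of $Z_i'$ contributed by this type, then
$\Cov(H,p)=\E H\cdot(\E_{\mu_i}p-\E p)$. Summing over loose types and using
$\E Z_i'\leq1$ proves the first bound in \eqref{eq:two}.

\smallskip
\emph{Other sequences.} Consider the shortest prefix $S_1,\dots,S_l$ that
is not loose. We claim that its characteristic vectors are linearly
independent. The first $l-1$ are independent, since they form a loose
sequence. Suppose that $\mathbf1_{S_l}$ is a linear combination of them.
Then $S_l$ contains the private elements, relative to
$S_1,\dots,S_{l-1}$, of every set with a nonzero coefficient. Each set has
more than $k/2$ such elements, so at most one coefficient is nonzero. This
forces $S_l$ to equal an earlier set, a contradiction.

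There are $O(m^{lk-k/2})$ such prefixes of length $l$, because each covers
at most $lk-k/2$ elements. Since $q\geq\binom mk$, their total expectation
is
\[
 O(m^{lk-k/2}q^{-l})=O(m^{-k/2}).
\]
Appending one more set in all possible ways multiplies the total
expectation by $O(1)$. Indeed, $O(1)$ sets lie inside the current union.
Every other set has a new coordinate, so its equation holds with
conditional probability $1/q$, and these sets together contribute a factor
of at most $\lambda\leq1$. At most $j$ sets are appended, which proves the
second bound in \eqref{eq:two}.
\end{proof}

\subsection{Polynomial-size DNF formulas}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We may assume that $\delta\leq1/2$ and that $n$ is large. Put
$\alpha=\delta/3$, and let $k$ be given by Lemma~\ref{lem:block} for the
parameters $\alpha$ and $2C+2$. Set $m=\lfloor n^{1-2\alpha}\rfloor$. Let
$q$ be the least power of $2$ with $\lambda\leq m^{-\alpha}$, and let $f$
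be the function of Lemma~\ref{lem:or}.

Then $q=n^{O(1)}$, $M\leq2m^\alpha$, and $\E f=\frac12+o(1)$. Since
$m\geq\sqrt n$,
\begin{equation}\label{eq:symbols}
 \corr_{m^{1-\alpha}}(f)=O(Mm^{-2C-2})=o(n^{-C}).
\end{equation}
Moreover, $m^{1-\alpha}=\omega(n^{1-\delta})$, because
$(1-2\alpha)(1-\alpha)>1-\delta$.

Identify $\F_q$ with $\zo^{\log q}$. The function has $Mm\log q=o(n)$ input
bits, which we pad to $n$ with dummy variables. It has a DNF formula with
one term for each choice of a block, a $k$-element set in that block, and
an assignment to the set that sums to zero. This formula has width
$k\log q=O(\log n)$ and size $M\binom mkq^{k-1}=n^{O(1)}$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:indist}]
Let $\mu_b$ be uniform on $f^{-1}(b)$. On the polynomials of degree at most
$n^{1-\delta}$, with the supremum norm, the functional
\[
 p\mapsto\E_{\mu_1}p-\E_{\mu_0}p=\frac{\Cov(f,p)}{\Var f}
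\]
has norm $\epsilon=o(n^{-C})$. By the Hahn--Banach theorem, it is
represented by a signed measure $\nu=\nu^+-\nu^-$ on $\zo^n$ with
$\|\nu\|_1\leq\epsilon$. The nonnegative measures $\mu_1+\nu^-$ and
$\mu_0+\nu^+$ agree on all these polynomials, including the constant $1$.
Normalizing them gives the required pair.
\end{proof}

\subsection{Linear degree}

\begin{proof}[Proof of Theorem~\ref{thm:linear}]
We first obtain degree $n/\log^{O(1)}n$. Set
\[
 m=\Bigl\lfloor\frac{n}{\log^{13}n}\Bigr\rfloor,\qquad
 r=\lceil2\log\log m\rceil,\qquad k=32^r,\qquad T=\frac{m}{\log^{15}m}.
\]
Then $k=O(\log^{10}m)$ and $160^r=O(\log^{14.7}m)$. Also
$\delta_r\leq2/\log m$, so $T^{\delta_r}\leq4$. Thus, for large $n$,
Corollary~\ref{cor:general} applies on $m$ coordinates with $K=1$.

Let $q$ be the least power of $2$ with $\lambda\leq1/\log m$. We have
$\Cov(Z,p)=\lambda(\E_{\pi_{m,k,0}}p-\E p)$. By \eqref{eq:second}, every
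bounded $p$ of degree less than $T$ therefore satisfies
\[
 |\Cov(g,p)|\leq\lambda T^{-1/3}+\lambda^2.
\]
Let $h$ be the disjunction given by Lemma~\ref{lem:or}, viewed as a
function of $N=Mm\log q$ bits. Since $M=O(\log m)$ and
$\log q=O(\log^{11}m)$, we have $N=O(n/\log n)$, and $h$ has a DNF formula
of polylogarithmic width. Moreover, $\E h=\frac12+o(1)$, and $h$ has
covariance $O(1/\log m)$ with every bounded polynomial of degree less than
$T$.

We now amplify the degree with a sparse linear map. Let
$H=[\,I_N\mid H'\,]\in\F_2^{N\times n}$, where the entries of $H'$ are
independent and equal $1$ with probability $\rho=(\log n)/T$. By the
Chernoff bound, with probability $1-o(1)$ every row of $H$ has Hamming
weight at most $2\rho n+1=\log^{O(1)}n$.

If $v\in\F_2^N$ has Hamming weight $|v|\geq T$, then the coordinates of
$v^{\mathsf T}H'$ are independent, and each equals $1$ with probability
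\[
 \tfrac12-\tfrac12(1-2\rho)^{|v|}\geq\tfrac12-\tfrac1n.
\]
Put $d=(n-N)/2-\sqrt{Nn}-1=(\frac12-o(1))n$. By Hoeffding's inequality,
$|v^{\mathsf T}H|\leq d$ with probability at most $e^{-2N}$. A union bound
over $v$ lets us fix a matrix $H$ whose rows have polylogarithmic weight
and which satisfies $|v^{\mathsf T}H|>d$ whenever $|v|\geq T$.

Define $f(y)=h(Hy)$. Each term of $h$ becomes a function of
polylogarithmically many bits of $y$, so $f$ has a DNF formula of
polylogarithmic width. Since $H$ has full row rank, $Hy$ is uniform and
$\E f=\E h$.

Given a bounded $p$ of degree at most $d$, define the bounded function
$\bar p(x)=\E[p(y)\mid Hy=x]$. Its Fourier coefficient at $v$ is
$\hat p(H^{\mathsf T}v)$, which vanishes for $|v|\geq T$. Hence
$\deg\bar p<T$, and $\Cov(f,p)=\Cov(h,\bar p)=O(1/\log m)$.
\end{proof}

\subsection{Multiparty and quantum communication}

We use the generalized inner product over $\F_q$, shifted so that its value
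is exactly uniform:
\[
 \Gamma(y,u_1,\dots,u_\kappa)=y+\sum_{l=1}^\ell\prod_{j=1}^\kappa u_{j,l},
 \qquad y\in\F_q,\quad u_j\in\F_q^\ell.
\]
The first player's argument is $(y,u_1)$, and the $j$-th player's argument
is $u_j$ for $j\geq2$. For $f\colon\F_q^N\to\zo$, let $f\circ\Gamma$ denote
$f$ applied to $N$ independent copies of $\Gamma$.

\begin{lem}\label{lem:lift}
Let $1\leq d\leq N$ be an integer. Put $\beta=1-(1-1/q)^{\kappa-1}$ and
$\eta=\beta^{\ell/2^{\kappa-1}}$, and suppose that $\eta\leq d/(2eNq)$.
Then every bounded function $\Pi$ of weight at most $w$ satisfies
\[
 |\Cov(f\circ\Gamma,\Pi)|\leq\corr_d(f)+2w\,2^{-d}.
\]
\end{lem}

\begin{proof}
Let $x\in\F_q^N$ be the vector of gadget values, and put
$p(x)=\E[\Pi\mid x]$. Then $x$ is uniform, $p$ is bounded, and
$\Cov(f\circ\Gamma,\Pi)=\Cov(f,p)$.

The characters of $\F_q^N$ are $\phi_a(x)=(-1)^{\Tr\sum_ia_ix_i}$, where
$\Tr$ is the trace to $\F_2$. Suppose that $a$ has $s$ nonzero coordinates,
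and apply Fact~\ref{fact:bns} to $\phi_a$ as a function of the players'
arguments. In the product over $b_2,\dots,b_\kappa$ the shifts $y$ cancel,
leaving $-1$ raised to the power
\[
 \Tr\sum_{i,l}a_i\,u_{i,1,l}
 \prod_{j=2}^\kappa\bigl(u_{i,j,l}^0+u_{i,j,l}^1\bigr).
\]
The mean over the first argument is $1$ if all $s\ell$ products with
$a_i\neq0$ vanish, and $0$ otherwise. They all vanish with probability
$\beta^{s\ell}$. Hence $|\E[\phi_a\chi]|\leq\eta^s$ for every cylinder
intersection $\chi$, and so $|\hat p(a)|\leq w\eta^s$.

Write $p=p_1+p_2$, where $p_2$ collects the characters with $s>d$. Then
\[
 \|p_2\|_\infty\leq w\sum_{s>d}\binom Ns q^s\eta^s
 \leq w\sum_{s>d}\Bigl(\frac{eNq\eta}{d}\Bigr)^s\leq w\,2^{-d}.
\]
Thus $p_1$ has degree at most $d$ and $\|p_1\|_\infty\leq1+w2^{-d}$. It
follows that
\[
 |\Cov(f,p)|\leq(1+w2^{-d})\corr_d(f)+w2^{-d}.
\]
Since $\corr_d(f)\leq1$, this proves the lemma.
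\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:comm}]
A protocol with acceptance probability $\Pi$ computes $F$ on a uniform
input with probability
\[
 \tfrac12+\tfrac12\E[(2F-1)(2\Pi-1)]
 \leq\tfrac12+2|\Cov(F,\Pi)|+\bigl|\E F-\tfrac12\bigr|.
\]
In both parts we take $F=f\circ\Gamma$, so that $\E F=\E f=\frac12+o(1)$.
It remains to bound the covariance.

For (1), let $f\colon\F_q^N\to\zo$ be the function in \eqref{eq:symbols},
where $N=Mm\leq q$. Put $d=\lfloor m^{1-\alpha}\rfloor$ and
$\ell=3\cdot2^{\kappa-1}$. For large $n$,
\[
 \eta\leq(\kappa/q)^3\leq\frac{1}{2eq^2}\leq\frac{d}{2eNq}.
\]
Each argument of $F$ has at most $(\ell+1)N\log q=o(n)$ bits, which we pad
to $n$. Each term of $f$ involves $k$ field elements, and hence
$O(\log n)$ input bits of $F$. So $F$ has a polynomial-size DNF formula.
Since $d=\omega(n^{1-\delta})$, Fact~\ref{fact:weight} and
Lemma~\ref{lem:lift} give $|\Cov(F,\Pi)|=o(1)$ for every protocol of cost
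at most $n^{1-\delta}$.

For (2), take $q=2$, and choose a constant $\ell$ with $\eta\leq1/(12e)$.
Let $f$ be the function of Theorem~\ref{thm:linear} on
$N=\lfloor n/(\ell+1)\rfloor$ bits, and put $d=\lceil N/3\rceil$. The
composition multiplies the width by a constant. Fact~\ref{fact:weight} and
Lemma~\ref{lem:lift} give $|\Cov(F,\Pi)|=o(1)$ for every protocol of cost
at most $c_\kappa n$, provided that $c_\kappa>0$ is small enough.

Fact~\ref{fact:weight} covers quantum protocols when $\kappa=2$, so both
arguments apply to them as well.
\end{proof}

\end{document}
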